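\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Kfin}{K_{\mathrm{fin}}}
\newcommand{\Krel}{K_{\mathrm{rel}}}
\newcommand{\Knbd}{K_{\mathrm{nbd}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Perf}{Perf}

\newtheorem{thm}{Theorem}[section]
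\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Commuting automorphisms and the $\gamma$-filtration]{Commuting Automorphisms and the $\gamma$-Filtration on Higher $K$-Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the filtration of $K$-theory by commuting automorphisms, due to Goodwillie, Lichtenbaum and Grayson, is rationally the $\gamma$-filtration for every regular noetherian ring of finite dimension. Neither a ground field nor sheafification is needed. It follows that Grayson's spectral sequence for a regular scheme degenerates rationally, and that its terms are the Adams eigenspaces. For an arbitrary commutative ring $R$ we prove, integrally, that every element of $F^n_\gamma K_n(R)$ is the class of an $n$-cube, i.e., of a projective module with $n$ commuting automorphisms. In particular, every element of $K_2(R)$ is the Milnor symbol of two commuting matrices.
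\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a commutative ring. The simplest of Grayson's generators of $K_n(R)$ \cite{Gr12} are the \emph{$n$-cubes} $[P;A_1,\dots,A_n]$, given by $n$ commuting automorphisms of a finitely generated projective module $P$. Harris and K\"ock \cite{HK} have computed the exterior power operations of \cite{HKT} on cubes and have deduced that the subgroup generated by cubes is stable under these operations. The operations have since been shown to agree with the classical ones \cite{KZ}. They define the $\gamma$-filtration: for $m\ge1$, the subgroup $F^t_\gamma K_m(R)$ is generated by the elements $a\cdot\gamma^k(x)$ with $a\in F^j_\gamma K_0(R)$, $x\in K_m(R)$, $k\ge 1$ and $j+k\ge t$. Rationally, it is the sum of the Adams eigenspaces $K_m(R)^{(i)}$ with $i\ge t$. In this paper we show that commuting automorphisms describe this filtration.

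Our first result (Theorem~\ref{thm:cubes}) holds without hypotheses and without denominators.

\begin{thmA}
Let $R$ be a commutative ring and let $n\ge1$. Every element of $F^n_\gamma K_n(R)$ is the class of an $n$-cube.
\end{thmA}

For $n=2$ this says that every element of $K_2(R)$ is a symbol $A\star B$ in the sense of Milnor (Corollary~\ref{cor:K2}).

Our second result concerns the weight filtration proposed by Goodwillie and Lichtenbaum. For a regular noetherian ring $R$, Grayson \cite{Gr95} has constructed a tower
\[\cdots\to W^2(R)\to W^1(R)\to W^0(R)\simeq K(R),\]
in which $W^t(R)$ is a $t$-connective spectrum built from $t$-tuples of commuting automorphisms over polynomial rings over $R$. He has shown that its layers come from explicit complexes of abelian groups, and has left open whether the tower is really a filtration by Adams weights. Theorem~\ref{thm:weights} settles this for all regular rings of finite dimension.

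\begin{thmB}
Let $R$ be a regular noetherian ring of finite Krull dimension and let $m\ge t\ge1$. The image of $\pi_mW^t(R)\to K_m(R)$ contains $F^t_\gamma K_m(R)$, and this map induces an isomorphism
\[\pi_mW^t(R)\otimes\QQ\ \cong\ F^t_\gamma K_m(R)\otimes\QQ\ =\ \bigoplus_{i\ge t}K_m(R)^{(i)}.\]
\end{thmB}

So, up to torsion, the $n$-cubes over a regular ring give exactly $F^n_\gamma K_n(R)$, and we obtain a presentation of this group (Corollary~\ref{cor:presentation}). For every regular noetherian scheme of finite dimension, Grayson's spectral sequence degenerates rationally and its terms are the Adams eigenspaces. These eigenspaces are also computed by the Zariski hypercohomology of the motivic complexes of Suslin and Voevodsky (Corollary~\ref{cor:motivic}).

The closest earlier results are the following. For smooth schemes over a field, Suslin \cite{Su}, following work of Walker \cite{Wa96}, has identified the \emph{sheafified} layers of Grayson's tower with the motivic complexes. Over a perfect field, Garkusha and Panin \cite{GP} have identified the sheafified tower with the slice tower. These results are integral, and so are stronger than ours where they apply. They rest on Voevodsky's theory of presheaves with transfers over a field. Walker \cite{Wa00} has shown that a variant of the tower, defined with projective lines, rationally induces the $\gamma$-filtration for smooth varieties in characteristic zero. Levine \cite{Le01} has compared a different tower, the homotopy coniveau tower, with the $\gamma$-filtration for smooth schemes over a base of dimension at most one. Theorem~A is a global counterpart of the comparison between Milnor $K$-theory and $F^n_\gamma K_n$ for fields \cite{So} and for local rings with infinite residue field \cite{NS}. For the relation of automorphisms to $K_2$ and to Milnor $K$-theory see also \cite{Gr79} and \cite{Gre}.

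Both theorems follow from one moving theorem (Theorem~\ref{thm:moving}). An element of $K_t(R)$ defines a $K_0$-class on $(\PP^1_R)^t$ relative to the toric boundary. It comes from commuting automorphisms if it can be supported away from this boundary. We pass to a double along the boundary, as in \cite{Le94} and \cite{BK}, and represent a class of $\gamma$-filtration $t$ by families of $0$-cycles on the double. We then put each family on a family of curves and move it off one part of the boundary at a time. The last step is the familiar use of the relative Picard group of a curve whose boundary has an affine neighbourhood, see \cite{SV}. Comparisons between relative $K_0$ and cycles that avoid a divisor are known under affineness hypotheses \cite{Iw,IK}. Our boundary is projective of relative dimension $t-1$, and the main point is the construction of the curves (Lemma~\ref{lem:curve}).

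\medskip
\noindent\textbf{Conventions.} We write $K$ for the non-connective $K$-theory spectrum of perfect complexes, and we use localisation, Zariski descent and the projective bundle theorem \cite{TT} freely. Products without a subscript are taken over $\ZZ$.

\section{Moving Classes off the Boundary}\label{sec:moving}

This section contains the geometric part of the paper. We state the moving theorem, represent elements of the $\gamma$-filtration by cycles (Lemma~\ref{lem:cycles}), embed cycles into curves (Lemma~\ref{lem:curve}) and then prove the theorem.

\medskip

We fix $t\ge1$ and put $Y=(\PP^1)^t$, with coordinates $y_1,\dots,y_t$. For a scheme $V$ over $Y$, let $\partial_jV$ be the preimage of the divisor $y_j\in\{0,\infty\}$, and let $\partial V=\bigcup_j\partial_jV$. Let $T$ be a noetherian affine scheme. By a \emph{neighbourhood} we mean an open subset $U$ of $T\times Y$ that contains $T\times\partial Y$. The complements of neighbourhoods are exactly the closed subsets of $T\times\Gm^t$ that are finite over $T$. For $V$ over $T\times Y$ we write $V_U$ for the preimage of $U$.

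Let $C$ be the curve obtained by gluing two copies of $\PP^1$, the first and the second \emph{sheet}, along $\{0,\infty\}$. If $f$ is a section of $\cO(2)$ with divisor $0+\infty$, then $C$ is the closed subscheme $z(z-f)=0$ of the total space $\mathbb L$ of $\cO(2)$. We put
\[B=T\times C^t.\]
This scheme is finite and flat over $T\times Y$. Let $\rho_j\colon B\to B$ be the morphism that folds the $j^{\rm th}$ factor $C$ onto its first sheet. The $\rho_j$ are commuting idempotent morphisms over $T\times Y$.

\begin{thm}\label{thm:moving}
Let $U$ be a neighbourhood and let $x\in F^t_\gamma K_0(B_U)$. There is a neighbourhood $U'\subseteq U$ such that
\[(1-\rho_1^*)\cdots(1-\rho_t^*)\,x=0\quad\textrm{ in }\quad K_0(B_{U'}).\]
\end{thm}

To keep track of Koszul complexes we use derived schemes, and fibre products and zero loci in this section are derived. We write $Z^\cl$ for the classical scheme underlying $Z$; properness and dimensions of fibres refer to $Z^\cl$. A morphism is \emph{quasi-smooth} if, locally, its source is the zero locus of finitely many functions on a smooth scheme over its target, see \cite{KR}. The direct image along a proper quasi-smooth morphism preserves perfect complexes \cite{To}, and it satisfies base change and the projection formula. If $Z$ is affine, then $Z$ and $Z^\cl$ have the same vector bundles up to isomorphism; moreover, sections of vector bundles and morphisms to schemes that are smooth over a given base extend from $Z^\cl$ to $Z$.

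We also use the following case of the avoidance lemma of Gabber, Liu and Lorenzini \cite[Theorem~5.1]{GLL}.
\begin{itemize}
\item[(Av)] Let $Q$ be quasi-projective over a noetherian affine scheme $T$, let $\cL$ be very ample on $Q$ and let $Z\subseteq Q$ be a closed subscheme. For every sufficiently large $m$, there is a section of $\cL^m$ whose zero set contains no positive-dimensional irreducible component of a fibre of $Z\to T$.
\end{itemize}

\begin{defn}
Let $\cK$ be the colimit of the groups $K_0(B_U)$ over all neighbourhoods $U$. A \emph{cycle} is an affine derived scheme $Z$ with a quasi-smooth morphism $\pi\colon Z\to B$ of virtual relative dimension $-t$ such that $Z_U\to B_U$ is proper for some neighbourhood $U$. A cycle defines a map $\pi_*\colon K_0(Z)\to\cK$. For $J\subseteq\{1,\dots,t\}$, let $\cK_J\subseteq\cK$ be the sum of the images of these maps for all cycles $Z$ with $\partial_jZ=\emptyset$ for all $j\in J$.
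\end{defn}

\begin{lem}\label{lem:cycles}
The image of $F^t_\gamma K_0(B_U)$ in $\cK$ is contained in $\cK_\emptyset$.
\end{lem}

\begin{proof}
Let $x\in F^t_\gamma K_0(B_U)$. By the splitting principle, there is a tower of projective bundles $p\colon Q\to B_U$, of constant relative dimension $q$ say, such that $p^*x\in I^t$. Here $I\subseteq K_0(Q)$ is the ideal generated by the elements $1-[\cL^{-1}]$ for all line bundles $\cL$; very ample $\cL$ suffice. On a $\PP^r$-bundle, the direct image of $(1-[\cO(-1)])^r$ is $1$. Hence there is $\omega\in I^q$ with $p_*\omega=1$, and
\[x=p_*(\omega\cdot p^*x)\in p_*(I^n),\qquad n=q+t.\]
The fibres of $Q\to T$ have dimension at most $n$.

We claim that, for $0\le k\le n$, every element of $I^k$ is a sum of direct images of classes $y\in K_0(Z)$, where $Z\subseteq Q$ is the zero locus of $k$ sections of line bundles and has fibres of dimension at most $n-k$ over $T$. This is clear for $k=0$. Given such $Z$ and $y$ with $k<n$, and a very ample $\cL$, we have
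\[(1-[\cL^{-1}])\,y=(1-[\cL^{-m-1}])\,[\cL^m]\,y-(1-[\cL^{-m}])\,[\cL^m]\,y.\]
For large $m$, the two terms are direct images from the zero loci on $Z$ of the sections of $\cL^{m+1}$ and $\cL^m$ given by (Av). This proves the claim by induction.

We may therefore assume that $x$ is the direct image of a class on such a $Z$ with $k=n$. Then $Z\to B_U$ is proper and quasi-smooth of virtual relative dimension $-t$, and $Z$ is quasi-finite over $T$. By Zariski's Main Theorem, $Z^\cl$ is open in a finite, hence affine, $T$-scheme $\overline Z$. The subset $\partial Z$ is proper over $T$ and so is closed in $\overline Z$. Choose a function on $\overline Z$ that is $1$ on $\partial Z$ and vanishes outside $Z$. Its non-vanishing locus defines an affine open subscheme $Z'\subseteq Z$ containing $\partial Z$. The image of $Z\setminus Z'$ in $U$ is closed and misses the boundary, so $Z'$ and $Z$ agree over a smaller neighbourhood. Thus $Z'$ is a cycle, and the image of $x$ in $\cK$ comes from $K_0(Z')$.
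\end{proof}

We now fix $j\in\{1,\dots,t\}$. Let $Y_1$ be obtained from $C^t$ by replacing the $j^{\rm th}$ factor with $\PP^1$, and let $B_1=T\times Y_1$. Then $B=B_1\times_{\PP^1}C$.

\begin{lem}\label{lem:curve}
Let $Z$ be a connected cycle and let $\cE$ be a non-zero vector bundle on $Z$. There are an affine derived scheme $S$ over $B_1$ and a $B$-morphism $Z\to\wt S:=S\times_{B_1}B$ with the following properties.
\begin{enumerate}
\item[(a)] $S\to B_1$ is quasi-smooth of virtual relative dimension $1-t$, and it is proper over some neighbourhood.
\item[(b)] $Z\to\wt S$ is a quasi-smooth closed immersion of virtual codimension $1$.
\item[(c)] $\cE$ is the pullback of a vector bundle on $S$.
\end{enumerate}
\end{lem}

\begin{proof}
We embed $Z$ with trivial normal bundle into a scheme that is defined over $\ZZ$, spread out the equations of $Z$, and then correct them at infinity.

\emph{Step 1: the ambient scheme.} We call a $Y_1$-scheme $V$ \emph{good} if $V=\overline V\setminus H$, where $\overline V$ is smooth and projective of constant relative dimension over $Y_1$ and $H$ is an ample effective Cartier divisor that is flat over $Y_1$. Good schemes are affine. We need three constructions.
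\begin{enumerate}
\item[(i)] Embed $Y_1$ into some $\PP^N$. The complement of the incidence divisor in $Y_1\times(\PP^N)^\vee$ is good. It is a torsor under a vector bundle on $Y_1$ (Jouanolou's device), so $Z\to Y_1$ lifts to it.
\item[(ii)] For $0<r<N$, let $G_{r,N}$ be the scheme of decompositions $\cO^N=\cF\oplus\cF'$ with $\cF$ of rank $r$. It is the complement, in a product of two Grassmannians, of the divisor $\det(\cF\oplus\cF'\to\cO^N)=0$, which is ample and flat over $\ZZ$. So $V\times G_{r,N}$ is good if $V$ is. Every non-zero vector bundle on $Z$ is the pullback of $\cF$ along a morphism to some $G_{r,N}$.
\item[(iii)] If $V$ is good, so is the total space of the restriction to $V$ of a vector bundle on $\overline V$. Indeed, in the projective completion we may take the hyperplane at infinity plus a large multiple of the preimage of $H$.
\end{enumerate}
By (i) and (ii), there is a $Y_1$-morphism from $Z$ to a good scheme $V_0$ from which $\cE$ is pulled back. We write $\Theta$ for tangent bundles and tangent complexes. Choose a morphism $Z\to G_{r,N}$ such that
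\[[\cF]\equiv[\Theta_{Z/B}]-[\Theta_{V_0/Y_1}]\quad\textrm{ in }\quad K_0(Z)/\ZZ\cdot1.\]
Let $V$ be the total space of
\[\cF\oplus\End(\cF)\oplus\End(\cF')\oplus\cO^k\]
over $V_0\times G_{r,N}$. It is good by (iii). The tangent bundle of $G_{r,N}$ is $\Hom(\cF,\cF')\oplus\Hom(\cF',\cF)$, and its sum with $\End(\cF)\oplus\End(\cF')$ is free. We map $Z$ to $V$ by the zero section in the first three summands and by $k$ generators of the $\cO(T)$-algebra $\cO(Z^\cl)$ in the last. Then $[\Theta_{V/Y_1}]\equiv[\Theta_{Z/B}]$ in $K_0(Z)/\ZZ\cdot 1$. Hence
\[Z\longrightarrow\wt V:=V\times_{Y_1}B\]
is a quasi-smooth closed immersion whose normal bundle is stably free. After increasing $k$, it is free. Its rank is $n=w+t$, where $w$ is the relative dimension of $V$ over $Y_1$.

\emph{Step 2: the equations.} Let $I\subseteq\cO(\wt V)$ be the ideal of $Z^\cl$ and let $M=\pi_0\fib(\cO(\wt V)\to\cO(Z))$. Then $M$ surjects onto $I$, and $M/IM$ is the conormal module. Elements of $M$ lifting a basis of $M/IM$ give functions $s_1,\dots,s_n\in I$ and a morphism from $Z$ to their zero locus. This morphism is a closed immersion with vanishing cotangent complex, so it identifies $Z$ with an open and closed part of the zero locus (cf.\ \cite[Section~2.3]{KR}). As we may change the lifts by elements of $IM$, the same holds for any functions that are congruent to $s_1,\dots,s_n$ modulo $I^2$.

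Let $V'=V\times_{\PP^1}\mathbb L$, which is good by (iii). The embedding $C\subset\mathbb L$ makes $\wt V$ a closed subscheme of $T\times V'$. We extend the $s_i$ to $T\times V'$ and write $I'$ for the ideal of $Z^\cl$ in $T\times V'$. Let $g_1,\dots,g_n$ be any functions on $T\times V'$ with $g_i\equiv s_i$ modulo $I'^2$, and let $S$ be their zero locus. Then $S$ is affine and is quasi-smooth over $B_1$ of virtual relative dimension $w+1-n=1-t$.

The scheme $V'\times_{Y_1}B$ is the total space of a line bundle over $\wt V$. The embedding $\wt V\subset T\times V'$ defines a section of it, whose image is an effective Cartier divisor. The pullback of this divisor to $\wt S$ is the zero locus of $g_1,\dots,g_n$ on $\wt V$, which contains $Z$ as an open and closed part. This gives (b). Property (c) holds because $\cE$ comes from $V_0$. It remains to choose the $g_i$ so that $S$ is proper over a neighbourhood.

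\emph{Step 3: the correction at infinity.} Write $V'=\overline{V'}\setminus H$ as in Step~1. The fibres of $H\to Y_1$ have dimension at most $w$, and those of $\partial Y_1\to\Spec\ZZ$ have dimension $t-1$. Thus the fibres of $\partial H\to\Spec\ZZ$ have dimension at most $n-1$. By (Av), there are $n-1$ sections of powers of $\cO(H)$ whose common zero scheme on $\partial H$ is finite over $\ZZ$. The Picard group of a finite $\ZZ$-scheme is torsion. So, by Serre vanishing, a further power of $\cO(H)$ has a section with no zero on this finite scheme. After taking powers and replacing $H$ with a multiple, we obtain sections $u_1,\dots,u_n$ of $\cO(H)$ with no common zero on $\partial H$.

Let $h$ be the canonical section of $\cO(H)$. Let $Z_2\subseteq T\times\overline{V'}$ be defined by the square of the ideal of the schematic closure of $Z^\cl$. Over some neighbourhood, $Z$ is proper over $B_1$ and so is already closed in $T\times\overline{V'}$. Therefore $Z_2$ is disjoint from $T\times\partial H$. For large $m$, each $h^ms_i$ extends to a section of $\cO(mH)$ on $T\times\overline{V'}$. By Serre vanishing, there are then sections $\sigma_i$ of $\cO(mH)$ on $T\times\overline{V'}$ with
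\[\sigma_i=h^ms_i\ \textrm{ on }Z_2\qquad\textrm{ and }\qquad\sigma_i=u_i^m\ \textrm{ on }T\times\partial H.\]
We put $g_i=\sigma_i/h^m$. Then $g_i\equiv s_i$ modulo $I'^2$. The common zero set of the $\sigma_i$ on $T\times H$ has closed image in $T\times Y$, and this image misses the boundary. Over its complement, $S$ is closed in $T\times\overline{V'}$ and hence is proper over $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moving}]
We have $\cK_{\{1,\dots,t\}}=0$, because a cycle with $\partial Z=\emptyset$ is empty over some neighbourhood. By Lemma~\ref{lem:cycles}, it therefore suffices to show that
\[(1-\rho_j^*)\,\cK_J\subseteq\cK_{J\cup\{j\}}\qquad\textrm{ for all $J$ and $j$}.\]
Let $x=\pi_*[\cE]$, where $Z$ is a connected cycle with $\partial_iZ=\emptyset$ for $i\in J$ and $\cE$ is a non-zero vector bundle on $Z$. We choose $S$ as in Lemma~\ref{lem:curve}, and write $q\colon\wt S\to B$ for the projection and $\rho\colon\wt S\to\wt S$ for the base change of $\rho_j$. By (c), $\cE$ extends to a bundle on $\wt S$, again denoted $\cE$, with $\rho^*\cE\cong\cE$. By (b), there are a line bundle $\cL$ on $\wt S$ and a section $\ell$ of $\cL$ such that $\cO_Z$ is the cone of $\ell\colon\cL^{-1}\to\cO_{\wt S}$. Thus $x=q_*\bigl([\cE](1-[\cL^{-1}])\bigr)$. With $\cM=\cL\otimes\rho^*\cL^{-1}$, base change gives
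\[(1-\rho_j^*)\,x=q_*\bigl([\cE\otimes\rho^*\cL^{-1}]\,(1-[\cM^{-1}])\bigr)\quad\textrm{ in }\quad\cK.\]

Let $\Sigma\subseteq\wt S^\cl$ be the first sheet, a copy of $S^\cl$, and let $\Sigma'=\bigcup_{i\in J}\partial_i\wt S^\cl$. As $\rho$ is the identity on $\Sigma$, the bundle $\cM$ is canonically trivial there. On $\Sigma'$, neither $\ell$ nor $\rho^*\ell$ has a zero, so $\ell/\rho^*\ell$ trivialises $\cM$. The two trivialisations agree on the scheme-theoretic intersection of $\Sigma$ and $\Sigma'$, and so they glue to a trivialisation on $\Sigma\cup\Sigma'$. Since $\wt S$ is affine, it extends to a section $\mu$ of $\cM$ on $\wt S$.

The zero locus $Z'$ of $\mu$ is a cycle by (a). It misses $\Sigma'$, and it misses $\partial_j\wt S$ because this set is contained in $\Sigma$. By the formula above, $(1-\rho_j^*)x$ is the direct image of a class on $Z'$. Hence it lies in $\cK_{J\cup\{j\}}$.
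\end{proof}

\section{Cubes and the $\gamma$-Filtration}\label{sec:cubes}

In this section we translate Theorem~\ref{thm:moving} into a statement about relative $K$-groups (Lemma~\ref{lem:relative}), and we relate these groups to commuting automorphisms (Lemmas~\ref{lem:compare} and~\ref{lem:supports}). We then prove Theorem~A. The first two lemmas involve $d$ additional affine lines, which are needed in Section~\ref{sec:weights}; for Theorem~A, the case $d=0$ suffices.

\medskip

Let $X$ be a noetherian affine scheme, let $d\ge0$ and let $m=d+t$. We write $\Af^d\times Y=L_1\times\dots\times L_m$ as a product of lines. We equip each affine line with the divisor $D=\{0,1\}$ and each projective line with $D=\{0,\infty\}$. Let $U\subseteq X\times\Af^d\times Y$ be a neighbourhood, with $T=X\times\Af^d$. For $J\subseteq\{1,\dots,m\}$, let $U_J\subseteq U$ be the locus where the coordinates indexed by $J$ lie in $D$. We write $K(U;D)$ for the total fibre of the cube $J\mapsto K(U_J)$.

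Let $\wt L_j$ be the double of $L_j$ along $D$, and let $\wt U$ be the preimage of $U$ in $X\times\wt L_1\times\dots\times\wt L_m$. Let $\wt U_J\subseteq\wt U$ be the locus where the coordinates indexed by $J$ lie on the first sheet. The cube $J\mapsto\wt U_J$ is split by the $m$ folding maps. So $\pi_0$ of the total fibre of $J\mapsto K(\wt U_J)$ is $eK_0(\wt U)$, where $e$ is the product of the idempotents $1-\rho^*$ over all $m$ folding maps $\rho$. The inclusion $U\to\wt U$ of the second sheets maps $U_J$ to $\wt U_J$ and hence induces a map
\[\delta\colon eK_0(\wt U)\longrightarrow K_0(U;D).\]

\begin{lem}\label{lem:double}
The map $\delta$ is surjective.
\end{lem}

\begin{proof}
We first treat one line $(L,D)$. Let $V$ be a noetherian scheme and let $U\subseteq V\times L$ be any open subset, with preimage $\wt U$ in $V\times\wt L$. Let $\Phi(U)$ be the fibre of the restriction from $K(\wt U)$ to the first sheet, and let $\Psi(U)$ be the fibre of $K(U)\to K(U\cap(V\times D))$. We claim that the restriction to the second sheet, $\Phi(U)\to\Psi(U)$, has a section that is natural in $(V,U)$.

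Let $p$ be one of the two points of $D$ and let $p'$ be the other. Let $U_p\subseteq V$ be the fibre of $U$ over $p$, and put
\[U^p=U\cap\bigl(U_p\times(L\setminus p')\bigr).\]
The fibre of $\Phi\to\Psi$ satisfies Zariski descent and vanishes on open sets that miss $V\times D$. Hence the square
\[\begin{array}{ccc}
\Phi(U)&\longrightarrow&\Phi(U^p)\oplus\Phi(U^{p'})\\
\downarrow&&\downarrow\\
\Psi(U)&\longrightarrow&\Psi(U^p)\oplus\Psi(U^{p'})
\end{array}\]
is cartesian. Over $L\setminus p'$, the two sheets meet only at $p$, so we can collapse the first sheet to $p$. By the definition of $U^p$, this gives a retraction of the double of $U^p$ onto its second sheet, which maps the first sheet into $U_p\times\{p\}$. So the right vertical map has a natural section, and therefore so has the left one.

The map $\delta$ is induced by a composite of $m$ maps of spectra, each of which removes the doubling in one direction. Each of them is the total fibre, over the other directions, of maps of the kind just considered. Hence each has a section.
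\end{proof}

The last vertex of the cube defining $K(X\times\Af^d\times Y;D)$ is a product of copies of $K(X)$. The inclusion of the copy belonging to $(0,\dots,0)$ induces an iterated boundary map
\[b\colon\Omega^mK(X)\longrightarrow K(X\times\Af^d\times Y;D).\]

\begin{lem}\label{lem:relative}
\textup{(a)} Every element of $\delta(eF^t_\gamma K_0(\wt U))$ vanishes in $K_0(U';D)$ for some neighbourhood $U'\subseteq U$.

\textup{(b)} If $x\in F^t_\gamma K_m(X)$, then $b(x)$ vanishes in $K_0(U';D)$ for some neighbourhood~$U'$.
\end{lem}

\begin{proof}
For (a), we apply Theorem~\ref{thm:moving} over the affine base $\wt T=X\times\wt L_1\times\dots\times\wt L_d$. Since $\wt T\to T$ is finite, every neighbourhood in $\wt T\times Y$ contains the preimage of a neighbourhood in $T\times Y$.

For (b), let $U=X\times\Af^d\times Y$. The operations $\gamma^k$, $k\ge1$, are induced by pointed self-maps of the $K$-theory space that are natural in the scheme; see \cite{GS} or \cite{BGMN}, and \cite{KZ} for the comparison of the various constructions. They therefore act on $\pi_0$ of total fibres (cf.\ \cite{Le97}) and commute with $b$ and $\delta$. These two maps are also $K_0(X)$-linear. We may assume that $x=a\cdot\gamma^k(x')$ with $a\in F^j_\gamma K_0(X)$ and $j+k\ge t$. By Lemma~\ref{lem:double}, $b(x')=\delta(\xi)$ for some $\xi\in eK_0(\wt U)$. The class $\xi$ has rank $0$, because it vanishes on $\wt U_{\{1,\dots,m\}}$, which meets every connected component. So $a\cdot\gamma^k(\xi)$ lies in $F^t_\gamma K_0(\wt U)$. It is fixed by $e$, and its image under $\delta$ is $b(x)$. Now (a) applies.
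\end{proof}

We turn to commuting automorphisms. For a small additive category $\cA$, let $\Aut^t\cA$ be the category of objects of $\cA$ with $t$ commuting automorphisms. Let $K^\oplus(\cA)$ be the direct-sum $K$-theory, i.e., the group completion of the groupoid of objects. An automorphism is a loop in this groupoid. This gives a natural map $K^\oplus(\Aut^1\cA)\to\Omega K^\oplus(\cA)$ that sends $(P;A)$ to the class of $A$ in $K_1$, see \cite[Section~9]{Gr95}. By iteration we obtain a natural map
\[c\colon K^\oplus(\Aut^t\cA)\longrightarrow\Omega^tK(\cA).\]

There is a second, geometric map with the same source and target. For a scheme $V$ we abbreviate $K(\Perf(\cA)\otimes_\ZZ\Perf(V))$ to $K(\cA\otimes V)$. If $\cA$ is the category $\cP(T)$ of vector bundles on an affine scheme $T$ and $V$ is flat and quasi-projective over $\ZZ$, this is $K(T\times V)$. To $(P;A_1,\dots,A_t)$ we assign the Koszul complex on $Y$ of the commuting maps
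\[y_j-A_j\colon P\otimes\cO_j(-1)\longrightarrow P,\]
where $\cO_j(-1)$ is pulled back from the $j^{\rm th}$ factor. This complex is contractible on each $\partial_jY$, so we obtain a natural map
\[\iota\colon K^\oplus(\Aut^t\cA)\longrightarrow K(\cA\otimes Y;D).\]

Let $i$ be the inclusion of the point $1$ into $\PP^1$. By the projective bundle theorem, $K(\cA\otimes\PP^1)$ is the sum of two copies of $K(\cA)$, embedded by pullback and by $i_*$. Restriction to $D$ is the diagonal on the first copy and is zero on the second. Hence
\[K(\cA\otimes\PP^1;D)=i_*K(\cA)\oplus b\,\Omega K(\cA),\]
and the projector onto the first summand is the direct image to the point followed by $i_*$. Applying this in each factor of $Y$, we obtain commuting idempotents $e_1,\dots,e_t$ on $K(\cA\otimes Y;D)$ and a natural retraction
\[r\colon K(\cA\otimes Y;D)\longrightarrow\Omega^tK(\cA)\]
of $b$. On homotopy groups, the kernel of $r$ is the sum of the images of the $e_j$. We also write $e_j$ for the idempotent on $K^\oplus(\Aut^t\cA)$ that replaces $A_j$ with $1$. The direct image of the complex $P\otimes\cO(-1)\to P$ along $\PP^1$ is $P$, so $e_j\iota=\iota e_j$.

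\begin{lem}\label{lem:compare}
\textup{(a)} There is an integer $\nu$, depending only on $t$, such that $r\iota$ is naturally homotopic to $\nu c$.

\textup{(b)} For every commutative ring $R$, the class of the cube $[P;A_1,\dots,A_t]$ in $K_t(R)$ is $\pm c(P;A_1,\dots,A_t)$, with a sign depending only on $t$.
\end{lem}

\begin{proof}
Let $\Lambda=\ZZ[y_1^{\pm1},\dots,y_t^{\pm1}]$. The $(2,1)$-category of small additive categories is semi-additive. So the product-preserving functors from it to spaces are the same as those to $E_\infty$-monoids \cite[Section~2]{GGN}. The groupoid of objects of $\Aut^t\cA$ is corepresented by the category of finitely generated free $\Lambda$-modules. By the universal property of group completion and the Yoneda lemma, homotopy classes of natural maps $K^\oplus(\Aut^t\cA)\to\Omega^tK(\cA)$ therefore correspond bijectively to elements of $K_t(\Lambda)$. The bijection is evaluation at $(\Lambda;y_1,\dots,y_t)$.

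The map $c$ corresponds to the product $\pm\{y_1,\dots,y_t\}$ of the units $y_j$. Since $r\iota e_j=0$, the element corresponding to $r\iota$ is killed by each specialisation $y_j\mapsto1$. By the fundamental theorem of $K$-theory, the elements with this property form the group $K_0(\ZZ)\cdot\{y_1,\dots,y_t\}$. This proves (a).

The isomorphism of \cite[Section~7]{Gr12} is obtained by iterating a natural map from the $K$-theory of acyclic binary complexes to $\Omega K$. That map sends the $1$-cube $[P;A]$ to the class of $A$, up to a universal sign. By the uniqueness just proved, its restriction to automorphisms is $\pm c$ for $t=1$. Iteration gives (b).
\end{proof}

For a noetherian affine scheme $T$, with $U$ running through the neighbourhoods in $T\times Y$, we put
\[\Krel(T)=K(T\times Y;D),\qquad\Knbd(T)=\operatorname*{colim}_UK(U;D),\]
\[\Kfin(T)=\operatorname*{colim}_U\,\fib\bigl(K(T\times Y)\to K(U)\bigr).\]
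Thus $\Kfin(T)$ is the $K$-theory of the perfect complexes on $T\times\Gm^t$ whose support is finite over $T$. As neighbourhoods contain the boundary, there is a natural fibre sequence
\begin{equation}\label{eq:fibre}
\Kfin(T)\longrightarrow\Krel(T)\longrightarrow\Knbd(T).
\end{equation}
The Koszul complex of $(P;A_1,\dots,A_t)$ resolves $P$, viewed as a sheaf on $T\times\Gm^t$. So $\iota$ factors as
\[K^\oplus(\Aut^t\cP(T))\to K(\Aut^t\cP(T))\to\Kfin(T)\to\Krel(T),\]
where the second term is Quillen's $K$-theory of the exact category $\Aut^t\cP(T)$.

\begin{lem}\label{lem:supports}
The map $K(\Aut^t\cP(T))\to\Kfin(T)$ is surjective on $\pi_0$. It is an equivalence if $T$ is regular.
\end{lem}

\begin{proof}
Let $T=\Spec R$. A closed subset of $T\times\Gm^t$ that is finite over $T$ lies in the zero set of polynomials $p_1(y_1),\dots,p_t(y_t)$ that are monic with invertible constant term, because $y_j$ and $y_j^{-1}$ are integral over $R$ on it. The rings $Q_N=R[y_1,\dots,y_t]/(p_1^N,\dots,p_t^N)$ are objects of $\Aut^t\cP(T)$. By the Artin--Rees lemma, a perfect complex $M$ supported on this zero set is quasi-isomorphic to a bounded complex of finitely generated $Q_N$-modules for some $N$. We resolve it by finitely generated free $Q_N$-modules. Since $M$ has finite Tor-dimension over $R$, a sufficiently high syzygy is projective over $R$. So $M$ is quasi-isomorphic to a bounded complex in $\Aut^t\cP(T)$, which proves the first statement.

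If $R$ is regular, then $\Kfin(T)$ is the $K$-theory of the abelian category of those $R[y_1^{\pm1},\dots,y_t^{\pm1}]$-modules that are finite over $R$, by Quillen's localisation theorem. The second statement now follows from the resolution theorem and the resolutions above.
\end{proof}

\begin{thm}\label{thm:cubes}
Let $R$ be a commutative ring and let $n\ge1$. Every element of $F^n_\gamma K_n(R)$ is the class of an $n$-cube $[P;A_1,\dots,A_n]$.
\end{thm}

\begin{proof}
As $K$-theory commutes with filtered colimits, we may assume that $R$ is noetherian. We take $t=n$, $d=0$ and $X=\Spec R$. Let $x\in F^n_\gamma K_n(R)$. By Lemma~\ref{lem:relative}(b), the element $b(x)\in\pi_0\Krel(X)$ vanishes in $\pi_0\Knbd(X)$. By \eqref{eq:fibre} and Lemma~\ref{lem:supports}, we have $b(x)=\iota(g)$ for some $g\in K_0^\oplus(\Aut^n\cP(X))$. Hence $x=r\iota(g)=\nu c(g)$ is an integral linear combination of cubes, by Lemma~\ref{lem:compare}. A sum of cubes is a cube. So is the negative of a cube: replacing $A_1$ with $A_1^{-1}$ changes the sign, as one sees over $\Lambda$.
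\end{proof}

For commuting matrices $A,B$ in the elementary group $E(R)$, Milnor \cite[\S8]{Mi} defines $A\star B\in K_2(R)$ as the commutator of lifts of $A$ and $B$ to the Steinberg group.

\begin{cor}\label{cor:K2}
For every commutative ring $R$, every element of $K_2(R)$ is of the form $A\star B$.
\end{cor}

\begin{proof}
We have $K_2(R)=F^2_\gamma K_2(R)$ by a theorem of Kratzer \cite{Kr}, see also \cite[Section~IV.5]{We}. So every element is of the form $c(P;A,B)$. Adding triples in which one automorphism is the identity does not change this element. We may thus assume that $P$ is free, and may then replace $A$ and $B$ with $\mathrm{diag}(A,A^{-1},1)$ and $\mathrm{diag}(B,1,B^{-1})$, which lie in $E(R)$. For $A,B\in E(R)$, both $c(P;A,B)$ and $A\star B$ are, up to sign, the image of the generator of $H_2(\ZZ^2)$ in $H_2(E(R))=K_2(R)$. Finally, $B\star A$ is the inverse of $A\star B$.
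\end{proof}

\section{The Weight Filtration of a Regular Ring}\label{sec:weights}

The aim of this section is Theorem~B (Theorem~\ref{thm:weights}). We show that the first term of \eqref{eq:fibre} has only weights $\ge t$ and that the last term, once made homotopy invariant, has only weights $<t$ in non-negative degrees. We then derive Corollaries~\ref{cor:presentation} and~\ref{cor:motivic}. Regular rings and schemes are assumed to be noetherian of finite Krull dimension.

\medskip

Let $X=\Spec R$ be regular. For a presheaf of spectra $E$ on smooth affine $X$-schemes, let $E^\Delta(T)=|E(T\times\Delta^\bullet)|$, where $\Delta^\bullet$ is the cosimplicial affine space. The presheaf $E^\Delta$ is homotopy invariant, and $E\simeq E^\Delta$ if $E$ is homotopy invariant.

Let $K^\oplus(T,\Gm^{\wedge t})$ be the summand of $K^\oplus(\Aut^t\cP(T))$ on which all $e_j$ vanish; equivalently, it is the quotient by the images of the $e_j$. By definition,
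\[W^t(R)=\Sigma^t\,\bigl|K^\oplus(X\times\Delta^\bullet,\Gm^{\wedge t})\bigr|.\]
We use two results of Grayson \cite[Sections~9 and~10]{Gr95}; for the first see also \cite[Section~4]{GP}.
\begin{itemize}
\item[(G1)] Turning an automorphism into a loop defines maps $W^{t+1}\to W^t$, so that $W^t(R)\to W^0(R)\simeq K(R)$ is induced by $c$. The cofibre of $W^{t+1}\to W^t$ is the canonical map from $W^t$ to $\Sigma^t|K_0^\oplus(X\times\Delta^\bullet,\Gm^{\wedge t})|$.
\item[(G2)] The map $K^\oplus(\Aut^t\cP(-))^\Delta\to K(\Aut^t\cP(-))^\Delta$ is an equivalence.
\end{itemize}

We also use the following facts about weights.
\begin{itemize}
\item[(W1)] On noetherian schemes of finite dimension, rational homotopy $K$-theory is a direct sum $KH_\QQ=\bigoplus_iK^{(i)}$ of presheaves of spectra. For regular $V$ we have $K(V)\simeq KH(V)$, and $\pi_mK^{(i)}(V)=K_m(V)^{(i)}$ is the eigenspace on which $\psi^k=k^i$. See \cite[Section~5.3]{Ri}, \cite{Ci} and \cite[Section~14.1]{CD}.
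\item[(W2)] Let $A$ be a regular local ring of dimension $q$ with residue field $k$. The weight $i$ part of the $K$-theory of $A$ with support in the closed point is $K^{(i-q)}(k)$, see \cite[Section~14.4]{CD}. It is zero for $i<q$, and is $\QQ$ in degree $0$ for $i=q$.
\item[(W3)] For a local ring $A$ we have $K_m(A)^{(i)}=0$ if $i>m\ge0$ \cite[Th\'eor\`eme~1]{So}.
\end{itemize}
The sequence \eqref{eq:fibre} is built from $K$ by finite limits and filtered colimits. So, on regular schemes, its rationalisation is the sum of fibre sequences $\Kfin^{(i)}\to\Krel^{(i)}\to\Knbd^{(i)}$.

\begin{thm}\label{thm:weights}
Let $R$ be a regular ring and let $m\ge t\ge1$.
\begin{enumerate}
\item[(a)] The image of $\pi_mW^t(R)\to K_m(R)$ contains $F^t_\gamma K_m(R)$.
\item[(b)] The map $\pi_mW^t(R)_\QQ\to K_m(R)_\QQ$ is injective, and its image is $\bigoplus_{i\ge t}K_m(R)^{(i)}$.
\end{enumerate}
\end{thm}

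The proof needs two lemmas. The first lets us compute with algebraic cubes instead of simplices. For a presheaf $E$ as above, let $E^{[1]}(T)$ be the fibre of the restriction $E(T\times\Af^1)\to E(T)\oplus E(T)$ to $0$ and $1$, and let $E^{[d]}$ be the $d$-fold iterate of this construction. Then $(E^{[d]})^\Delta\simeq(E^\Delta)^{[d]}\simeq\Omega^dE^\Delta$, so there is a natural map
\[\pi_0E^{[d]}(X)\longrightarrow\pi_dE^\Delta(X).\]

\begin{lem}\label{lem:cubical}
If the presheaves $\pi_jE$ are homotopy invariant for all $j<0$, then this map is surjective for all $d\ge0$.
\end{lem}

\begin{proof}
The hypothesis gives $(\tau_{<0}E)^\Delta\simeq\tau_{<0}E$. So $\pi_0E^\Delta=\pi_0(\tau_{\ge0}E)^\Delta$, which is a quotient of $\pi_0E$. This is the case $d=0$. It remains to see that $E^{[1]}$ satisfies the hypothesis again. Let $NE(T)$ be the fibre of the restriction $E(T\times\Af^1)\to E(T)$ to $0$. It is connective, and $E^{[1]}$ is the fibre of the restriction $NE\to E$ to $1$. Hence $\pi_jE^{[1]}=\pi_{j+1}E$ for $j\le-2$. Moreover, $\pi_{-1}E^{[1]}$ is the cokernel of $\pi_0NE\to\pi_0E$, which is the homotopy invariant presheaf $\pi_0E^\Delta$.
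\end{proof}

A neighbourhood over a closed subscheme of $T$ is the restriction of the neighbourhood over $T$ with the same complement. Therefore, in the notation of Section~\ref{sec:cubes},
\begin{equation}\label{eq:cubical}
\Knbd^{[d]}(X)=\operatorname*{colim}_UK(U;D),
\end{equation}
where $U$ runs through the neighbourhoods in $X\times\Af^d\times Y$.

\begin{lem}\label{lem:weights}
\textup{(a)} For regular affine $T$, we have $\Kfin^{(i)}(T)=0$ if $i<t$.

\textup{(b)} We have $\pi_d(\Knbd^{(i)})^\Delta(X)=0$ if $i\ge t$ and $d\ge0$.
\end{lem}

\begin{proof}
(a) We filter $\Kfin(T)$ by the codimension of supports. The graded pieces are sums, over the points $z\in T\times\Gm^t$ whose closure is finite over $T$, of the $K$-theory of the local ring at $z$ with support in $z$. Such a point is closed in its fibre. If it lies over $s\in T$, its local ring thus has dimension $t+\dim\cO_{T,s}\ge t$. Now (W2) applies.

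(b) On smooth affine $X$-schemes, $\Kfin$ is connective by Lemma~\ref{lem:supports}, and $\Krel$ is homotopy invariant. So $\Knbd$ satisfies the hypothesis of Lemma~\ref{lem:cubical}, and so does $\Knbd^{(i)}$. By that lemma and \eqref{eq:cubical}, it suffices to show that every $\alpha\in K_0(U;D)_\QQ$ of weight $i$ vanishes on a smaller neighbourhood.

By Lemma~\ref{lem:double}, we have $\alpha=\delta(e\xi)$ for some $\xi\in K_0(\wt U)_\QQ$. As $\wt U$ has an ample line bundle, $\xi$ is pulled back from a product of Grassmannians over $\ZZ$. We decompose it there into its weight components and pull these back. This gives $\xi=\sum_k\xi_k$, where $\xi_k\in F^k_\gamma K_0(\wt U)_\QQ$ and the image of $\xi_k$ in $KH_0(\wt U)_\QQ$ has weight $k$. The map $\delta e$ is built from pullbacks, and all $U_J$ are regular. So $\delta e$ factors through $KH_0(\wt U)_\QQ$ by a map that preserves weights, by (W1). Hence $\alpha=\delta(e\xi_i)$. Since $i\ge t$, Lemma~\ref{lem:relative}(a) finishes the proof.
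\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Let $d=m-t$. By (G2) and Lemma~\ref{lem:supports}, we have
\[\pi_d\Kfin^\Delta(X)=\pi_d\,\bigl|K^\oplus(\Aut^t\cP(X\times\Delta^\bullet))\bigr|,\]
and $\pi_mW^t(R)$ is the summand of this group on which all $e_j$ vanish. The maps $c$ and $r\iota=\nu c$ from this group to $K_m(R)$ vanish on the complementary summand.

(a) Let $x\in F^t_\gamma K_m(R)$. By Lemma~\ref{lem:relative}(b) and \eqref{eq:cubical}, the element $b(x)\in\pi_0\Krel^{[d]}(X)$ lifts to $\pi_0\Kfin^{[d]}(X)$. If $g\in\pi_d\Kfin^\Delta(X)$ is the image of a lift, then $\pm x=r\iota(g)=c(\nu g)$.

(b) We apply $(-)^\Delta$ to \eqref{eq:fibre}. By Lemma~\ref{lem:weights}, the long exact sequence shows that
\[\iota\colon G:=\pi_d\Kfin^\Delta(X)_\QQ\longrightarrow\pi_d\Krel(X)_\QQ\]
is injective, and that its image is the part of weight $\ge t$. On regular schemes, $r$ is the restriction to $(\PP^1\setminus\{1\})^t$, followed by the inverse of the equivalence
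\[b\colon\Omega^tK(X)\longrightarrow K(X\times(\PP^1\setminus\{1\})^t;D).\]
So $r$ preserves weights. It is also surjective, and therefore
\[r\iota(G)=\bigoplus_{i\ge t}K_m(R)^{(i)}.\]
This group is non-zero for $R=\Lambda$ and $m=t$, so $\nu\ne0$. Hence it is also the image of $c$.

Finally, let $g\in G$ satisfy $c(g)=0$ and $e_jg=0$ for all $j$. Then $\iota(g)$ lies in the kernel of $r$, which is the sum of the images of the $e_j$. It is also killed by all $e_j$. Thus $\iota(g)=0$, and so $g=0$.
\end{proof}

\begin{cor}\label{cor:presentation}
Let $R$ be a regular ring and let $n\ge1$. The classes of $n$-cubes form a subgroup of $K_n(R)$ that contains $F^n_\gamma K_n(R)$ with torsion quotient. The vector space $F^n_\gamma K_n(R)_\QQ$ is presented by the isomorphism classes $[P;A_1,\dots,A_n]$ and the following relations.
\begin{enumerate}
\item[(i)] The class of a direct sum is the sum of the classes.
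\item[(ii)] $[P;A_1,\dots,A_n]=0$ if $A_j=1$ for some $j$.
\item[(iii)] A cube over $R[s]$ has the same class at $s=0$ and at $s=1$.
\end{enumerate}
\end{cor}

\begin{proof}
These generators and relations present $\pi_nW^n(R)$. So the corollary follows from Theorem~\ref{thm:weights} with $m=t=n$ and from Lemma~\ref{lem:compare}(b).
\end{proof}

For a regular affine scheme $T$, let $\Cor(T,\Gm^t)$ be the free abelian group on the integral closed subschemes of $T\times\Gm^t$ that are finite and surjective over a component of $T$. Pullbacks are defined by Serre's Tor formula. Let $\Cor(T,\Gm^{\wedge t})$ be the quotient by the cycles lying in one of the subschemes $y_j=1$. The motivic complexes of Grayson and of Suslin and Voevodsky are the complexes of presheaves
\[\ZZ^{\rm Gr}(t)=K_0^\oplus(-\times\Delta^\bullet,\Gm^{\wedge t})[-t]\quad\textrm{ and }\quad\ZZ^{\rm SV}(t)=\Cor(-\times\Delta^\bullet,\Gm^{\wedge t})[-t].\]
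By (G1), $W^t/W^{t+1}=\ZZ^{\rm Gr}(t)[2t]$. Sheafifying the tower gives Grayson's spectral sequence
\[E_2^{p,q}=H^{p-q}_{\rm Zar}(X,\ZZ^{\rm Gr}(-q))\ \Longrightarrow\ K_{-p-q}(X)\]
for every regular scheme $X$.

\begin{cor}\label{cor:motivic}
Let $X$ be a regular scheme, not necessarily affine, and let $t\ge0$.
\begin{enumerate}
\item[(a)] Grayson's spectral sequence for $X$ degenerates rationally at $E_2$, and for all $p$ we have
\[H^p_{\rm Zar}(X,\ZZ^{\rm Gr}(t))_\QQ\ \cong\ K_{2t-p}(X)^{(t)}\ \cong\ H^p_{\rm Zar}(X,\ZZ^{\rm SV}(t))_\QQ.\]
\item[(b)] If $X$ is affine and $p\le t$, then already $H^p(\ZZ^{\rm SV}(t)(X))_\QQ\cong K_{2t-p}(X)^{(t)}$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:weights} and (W3), the composite $W^t_\QQ\to K_\QQ\to\bigoplus_{i\ge t}K^{(i)}$ is an equivalence on the local rings of $X$. Its target satisfies Zariski descent and is thus the sheafification of $W^t_\QQ$. The same holds for $t+1$. So, after sheafification, the composite $K^{(t)}\to W^t_\QQ\to(W^t/W^{t+1})_\QQ$ is an equivalence. This proves the degeneration and the first isomorphism in (a).

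The remaining statements are clear for $t=0$, so let $t\ge1$. In the proof of Lemma~\ref{lem:weights}(a), the points $z$ of codimension exactly $t$ are the generic points of the generators of $\Cor(T,\Gm^t)$. By (W2), the map that takes a module to its cycle therefore identifies $\Kfin^{(t)}(T)$ with $\Cor(T,\Gm^t)_\QQ$, placed in degree $0$, and it kills the other weights. In particular it commutes with pullbacks.

Let $X$ be affine, let $m=2t-p\ge t$ and let $G$ be as in the proof of Theorem~\ref{thm:weights}. We have just seen that $H^p(\ZZ^{\rm SV}(t)(X))_\QQ$ is the quotient of $G$ by its part of weight $>t$ and by the images of the $e_j$. The map $r\iota\colon G\to\bigoplus_{i\ge t}K_m(X)^{(i)}$ is surjective and preserves weights, and its kernel is the sum of the images of the $e_j$. This proves (b).

Now let $X$ be local. Then $\pi_mW^t_\QQ$ surjects onto both $H^p(\ZZ^{\rm Gr}(t)(X))_\QQ$ and $H^p(\ZZ^{\rm SV}(t)(X))_\QQ$, and in both cases the kernel is the part of weight $>t$. For the first group this follows from Theorem~\ref{thm:weights} and (W3), and for the second from the previous paragraph. Both complexes vanish in degrees $>t$. So the cycle map $\ZZ^{\rm Gr}(t)\to\ZZ^{\rm SV}(t)$ is a rational quasi-isomorphism on stalks, which gives the second isomorphism in (a).
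\end{proof}

The subgroup of cubes is the image of the map $\phi_n\colon\wt K^{\rm M}_n(R)\to K_n(R)$ from Grech's modified Milnor $K$-group \cite{Gre}, so Corollary~\ref{cor:presentation} determines this image up to torsion for regular $R$. By Theorem~\ref{thm:cubes} and Kratzer's theorem, $\phi_2$ is surjective for every commutative ring. We do not know whether $\phi_2$ is always injective; this would extend Matsumoto's theorem to all commutative rings. Our method also does not determine the torsion in $\pi_*W^t(R)$, so it does not give an integral analogue of Suslin's theorem in mixed characteristic.

\end{document}
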